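\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,pict2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\disp}[2]{#1\mbox{\rm-Disp}(#2)}
\newcommand{\pdisp}{\textsc{Poly-Disp}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\conv}{conv}

\title{Dispersing obnoxious facilities in a polygon is NEXP-hard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider continuous dispersion in the Euclidean plane: a simple polygon has to accommodate $k$
facilities whose pairwise distances are at least $\delta$. On a graph the analogous problem belongs
to NP, even when $k$ is exponential in the input length.

We prove that the planar problem is NEXP-hard, already for polygons with a constant number of
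vertices. It follows, without any complexity assumption, that the problem is not in NP and requires
exponential time. Its finite-precision version is NEXP-complete. The same lower bound holds for
packing congruent balls into a three-dimensional polyhedron, and into a convex polytope of
sufficiently large fixed dimension.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Facilities that are dangerous, or that interfere with one another, should be kept far apart.
Location theory has two classical continuous models for this task. In the first one the facilities
lie on a network, and in the second one they lie in a region of the plane. In both models a short
input may describe a space with room for exponentially many facilities, so that a solution cannot
be written down point by point. For graphs with unit edges this turns out to be harmless:
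Grigoriev, Hartmann, Lendl \& Woeginger \cite{GHLW} show that solutions can be compressed into
certificates of polynomial length. In this paper we show that no such compression exists in the plane.

For $\delta>0$, a set $S\subset\RR^d$ is \emph{$\delta$-dispersed} if the Euclidean distance
$|p-q|$ is at least $\delta$ for all distinct $p,q\in S$. Following the notation of \cite{GHLW}, we
write $\disp{\delta}{P}$ for the largest size of a $\delta$-dispersed subset of a compact set $P$.
Polygons are closed regions, and all numbers are encoded in binary.
\begin{quote}
Problem: Dispersion in a Simple Polygon (\pdisp)
\\[1.0ex]
Instance: A simple polygon $P$ with rational vertices; a rational $\delta>0$; an integer $k$.
\\[1.0ex]
Question: Is $\disp{\delta}{P}\ge k$?
\end{quote}

\subsection*{Known and related results.}
On graphs with unit edges, dispersion for a fixed rational $\delta$ is polynomially solvable when
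$2/\delta$ is an integer and NP-complete otherwise, and it stays in NP when $\delta$ is part of the
input \cite{GHLW}. Hartmann \& Lendl \cite{HL} treat irrational distances, Hartmann \& Marx \cite{HM}
treat graphs of bounded treewidth, and Jan{\ss}en \cite{Janssen} studies approximability.

In operations research, maximizing $\delta$ for a given planar region and a given $k$ is known as
the continuous $p$-dispersion problem; see Drezner \& Erkut \cite{DE} and Lai, Lin, Hao \& Wu
\cite{LLHW} for computational approaches. Araki \& Nakano \cite{AN} give an approximation scheme for
polygons and constant $k$. Baur \& Fekete \cite{BF} show that for rectilinear distances and unbounded
$k$, polygonal regions admit no polynomial time approximation scheme unless P$=$NP.

Dispersion is closely related to the packing of congruent objects. Packing unit squares is NP-hard
in polygons with holes by Fowler, Paterson \& Tanimoto \cite{FPT}, and in simple polygons by
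Abrahamsen \& Stade \cite{AS}. Two results show that exponentially many objects need not make a
packing problem harder. El-Khechen, Dulieu, Iacono \& van Omme \cite{EDIO} prove that packing
$2\times2$ squares into a grid polygon lies in NP, and Aamand, Abrahamsen, Ahle \& Rasmussen
\cite{AAAR} pack dominoes into such polygons in polynomial time. Much less is known for round
objects. Fomin, Golovach, Inamdar, Saurabh \& Zehavi \cite{FGISZ} point out that for equal circles in
a rectangle, both NP-hardness and membership in NP are open. Abrahamsen, Miltzow \& Seiferth
\cite{AMS} prove that several packing problems with explicitly listed pieces are
$\exists\RR$-complete; these problems still lie in PSPACE. For {\pdisp} we are not aware of any
earlier lower bound beyond NP-hardness.

\subsection*{Our results.}
We prove that Euclidean dispersion is intractable, and we do so unconditionally.
\begin{itemize}
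\item {\pdisp} is NEXP-hard for every fixed $\delta$, even if the number of vertices is bounded by a
constant. There is a constant $\beta>0$ such that no deterministic or nondeterministic algorithm
solves it in time $O(2^{\beta\ell})$ on inputs of length $\ell$. In particular, it is not in NP.
\item If the distance only has to be decided up to a given precision, then the problem is
NEXP-complete. Hardness holds already for relative precision $k^{-12}$.
\item Packing $k$ congruent balls into a polyhedron in $\RR^3$ is NEXP-hard.
\item In every sufficiently large fixed dimension, dispersion and ball packing are NEXP-hard even in
\emph{convex} polytopes with a constant number of facets.
\end{itemize}
Our polygons have exponentially thin features, and our containers are exactly one ball diameter
wide in at least one direction. The results do not cover convex polygons, nor the planar variant in
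which entire disks have to lie inside the polygon.

The reduction asks for so many facilities that they must crystallize into a slightly deformed
hexagonal lattice. The tiny displacements of the facilities then carry information along the lattice
lines. Encoding values by tiny displacements of balls is known from NP-hardness and parameterized
lower bounds, see for instance Marx \& Sidiropoulos \cite{MS}, and rows and columns that cross without
interacting are central in \cite{AS}. The new point is that a constant number of straight cuts
controls exponentially many such lines at once.

Section~\ref{sec:prel} provides the combinatorial problems from which we reduce.
Section~\ref{sec:oler} proves the crystallization result, which is a quantitative form of a theorem
of Oler \cite{Oler2}. Section~\ref{sec:main} contains the results on polygons, and
Section~\ref{sec:higher} those on higher dimensions.

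%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Notation and technical preliminaries}
\label{sec:prel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
For the whole paper we fix a set $A$ of integers $m\ge2$ which, as a language of binary strings of
length $\ell$, is NEXP-complete, lies in $\mathrm{NTIME}(2^{O(\ell)})$, and does not lie in
$\mathrm{NTIME}(2^{\ell})$. Padding gives a language with the first two properties, the
nondeterministic time hierarchy theorem \cite{SFM} gives one with the last two, and their disjoint
union has all three. All our reductions start from the question whether a given number $m$ is in $A$.

A \emph{tile} is a quadruple of colors for the bottom, top, left and right side of a square.
For integers $m$ and $n\ge m+4$, let $w_0w_1w_2\ldots$ be the word with the five \emph{blocks}
\[
w_0=\#,\qquad w_1=\star,\qquad w_2=\dots=w_{m+1}=1,\qquad w_{m+2}=\dots=w_{n-2}=0,\qquad
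w_i=\#\ \text{ for } i\ge n-1.
\]
A \emph{tiling} of a set of positions $(i,j)$ with $i,j\ge0$ assigns a tile to every position, so
that neighboring tiles agree on their common side and the tile at $(i,0)$ has bottom color $w_i$.
The following lemma is the standard simulation of Turing machines by Wang tiles, see van Emde Boas
\cite{vEB}; hardness with a fixed tile set also appears in Gottesman \& Irani \cite{GI}.

\begin{lemma}
\label{le:tiling}
There is a fixed finite set of tiles with the following property. Given $m$, one can compute in
polynomial time an odd integer $n\ge m+4$ with $O(\log m)$ bits, larger than any prescribed constant,
such that:
\begin{itemize}
\item If $m\in A$, then the quadrant $i,j\ge0$ has a tiling in which the columns $0$ and $n-1$
consist of a tile $(\#,\#,\circ,\circ)$.
\item If $m\notin A$, then the square $0\le i,j\le n-1$ has no tiling.
\end{itemize}
\end{lemma}
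\begin{proof}
The unary version of $A$ is in NP. Take a nondeterministic machine for it that has one tape with
left end marker $\triangleright$ and blank symbol $0$, and that runs for $m^{O(1)}$ steps on input
$\triangleright1^m$. We let it shuttle between two cells forever after accepting, and get stuck after
rejecting. Choose $n$ so that no computation leaves the first $n-2$ cells and every rejecting
computation has fewer than $n$ steps. Let $\star=(q_0,\triangleright)$, where $q_0$ is the initial
state. There are three kinds of tiles.
\begin{itemize}
\item Copy tiles $(\alpha,\alpha,\circ,\circ)$, where $\alpha$ is a tape symbol or $\#$.
\item For every transition from $(q,\alpha)$ to $(q',\alpha')$, the transition tile
$((q,\alpha),\alpha',\circ,q'_{\rightarrow})$ if the head moves right, and
$((q,\alpha),\alpha',q'_{\leftarrow},\circ)$ if it moves left.
\item For every state $q$ and tape symbol $\alpha$, the receiving tiles
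$(\alpha,(q,\alpha),q_{\rightarrow},\circ)$ and $(\alpha,(q,\alpha),\circ,q_{\leftarrow})$.
\end{itemize}
In every tiling, columns $0$ and $n-1$ consist of the copy tile for $\#$. Suppose that the bottom
colors of a row between these columns spell a configuration. Then the head position carries a
transition tile, which forces one receiving tile next to it. All other tiles are copy tiles, as every
receiving tile needs a transition tile as its neighbor. Hence the ways of tiling the row correspond
to the possible steps of the machine. An infinite computation tiles the quadrant, and a tiling of the
square yields a computation with $n$ steps.
\end{proof}

Next we rewrite tilings as sequences of numbers. A \emph{shift constraint} $(s,I,D)$ consists of an
integer $s\ge1$, an interval $I$ of integers, and a finite set $D\subset\ZZ$. It requires of a
sequence $x_1,x_2,\ldots$ that
\[
x_{r+s}-x_r\in D\qquad\text{for all } r\in I.
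\]
It holds \emph{with error $\theta$} if each of these differences is within distance $\theta$ of $D$.

\begin{lemma}
\label{le:shift}
There is a constant $B$ with the following property. Given $m$, and with $L=n^2$, one can compute in
polynomial time nine shift constraints on $x_1,\ldots,x_{2L}$ with sets $D\subseteq[-B,B]$, such that
constraints with the same shift $s$ have disjoint intervals and:
\begin{itemize}
\item If $m\in A$, then some sequence of integers from $[0,B]$ satisfies all constraints.
\item If $m\notin A$, then no sequence of real numbers satisfies all constraints with error $1/(10L)$.
\end{itemize}
\end{lemma}
\begin{proof}
We give every tile two \emph{codes}, so that all codes are distinct powers of two. Let $V$ be the set
of codes and $B=\max V$. A non-zero difference $v'-v$ of two codes determines both $v$ and $v'$.
Let $D_{\rm hor}$ consist of the differences $v'-v$ with $v\ne v'$ for which the tile of $v'$ fits to
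the right of the tile of $v$. Define $D_{\rm ver}$ in the same way for tiles $v'$ that fit on top of
$v$. Position $(i,j)$ of the square gets the number $r=1+i+jn$, and its tile will be stored in
$x_{L+r}$. The constraints are the following.
\begin{itemize}
\item The constraint $(1,[1,L-1],\{0\})$.
\item For each of the five blocks a constraint $(L,I,D)$. Here $I\subseteq[1,n]$ contains the numbers
of the positions $(i,0)$ in the block, and $D$ contains the codes of the tiles with the required
bottom color.
\item The constraint $(L,[n+1,L],V)$.
\item The constraints $(1,[L+1,2L-1],D_{\rm hor})$ and $(n,[L+1,2L-n],D_{\rm ver})$.
\end{itemize}
If $m\in A$, take the tiling from Lemma~\ref{le:tiling}. Set $x_1=\dots=x_L=0$, and let $x_{L+r}$ be
the first code of the tile in position $r$ for odd $r$, and its second code for even $r$. As $1$ and
$n$ are odd, the relevant differences are non-zero. The last tile of a row fits the first tile of the
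next row, and so all constraints hold.

Conversely, let a real sequence satisfy the constraints with error $1/(10L)$. We may assume $x_1=0$.
Then $|x_r|\le(L-1)/(10L)$ for $r\le L$, and every $x_{L+r}$ is within $1/10$ of a code. After rounding
to the nearest integers, every relevant difference is at distance less than $1$ from its set $D$ and
hence lies in it. The rounded sequence starts with $L$ zeros, and its other entries are the codes of a
tiling of the square. Therefore $m\in A$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The stability result for equilateral triangles}
\label{sec:oler}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
For a compact convex set $X\subset\RR^2$ with perimeter $\per(X)$ we define
\[
\Phi(X)=\frac{2}{\sqrt3}\area(X)+\frac12\per(X)+1.
\]
The following inequality is due to Oler \cite{Oler1}; Folkman \& Graham \cite{FG} give a short proof.

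\begin{theorem}[Oler's inequality]
\label{th:oler}
Every compact convex set $X\subset\RR^2$ satisfies $\disp{1}{X}\le\Phi(X)$.
\end{theorem}

Let $N\ge2$ be an integer and $k=(N+1)(N+2)/2$. An equilateral triangle $X$ of side $N+\lambda$ with
$0\le\lambda\le1$ has
\begin{equation}
\label{eq:phi}
\Phi(X)=\tfrac12(N+\lambda+1)(N+\lambda+2)\le k+2N\lambda.
\end{equation}
In this section, $T$ is an equilateral triangle of side $N+\eps$ with $0\le\eps\le\eps_0/N^3$, where
$\eps_0>0$ is a sufficiently small absolute constant. We subdivide $T$ into $N^2$ congruent
equilateral \emph{cells}, whose $k$ vertices are the \emph{grid points}. We fix a $1$-dispersed set
$S\subset T$ with $|S|=k$, and we show that $S$ is close to the grid. Stability results for hexagonal
patterns have a long history, see Gruber \cite{Gruber}. We need a bound that holds for every single
point and is linear in $\eps$. Our argument combines the Delaunay proof of Thue's theorem, as given by
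Chang \& Wang \cite{CW}, with an accounting of longest sides in the spirit of \cite{FG}.

Put $\eta=N\eps$ and $\kappa=1/(10N^2)$, so that $\eta\le10\eps_0\kappa$. The constants hidden in the
$O$-notation of this section are absolute and do not depend on $\eps_0$. Let $H=\conv S$.

\begin{lemma}
\label{le:cover}
We have $0\le\Phi(H)-k\le2\eta$ and $\area(T\setminus H)=O(\eta)$. Every corner of $T$ is within
distance $4\eta$ of $S$, and every point of $T$ is at distance less than $1-\kappa$ from $S$.
\end{lemma}
\begin{proof}
Area and perimeter are monotone on convex sets, so Theorem~\ref{th:oler} and \eqref{eq:phi} give
$k\le\Phi(H)\le\Phi(T)\le k+2\eta$. This proves the first two claims, and also
$\per(T)-\per(H)\le4\eta$. Cutting an equilateral triangle of side $\rho$ off a corner of $T$
decreases the perimeter by $\rho$, which proves the claim on the corners.

If some $z\in T$ had distance at least $1-\kappa$ from $S$, then scaling $S\cup\{z\}$ by
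$1/(1-\kappa)$ would give a $1$-dispersed set of $k+1$ points in a triangle of side $N+\lambda$, where
$\lambda=(\eps+N\kappa)/(1-\kappa)<1/(2N)$. This contradicts Theorem~\ref{th:oler} and \eqref{eq:phi}.
\end{proof}

We fix a Delaunay triangulation of $H$ with vertex set $S$. Thus no point of $S$ lies strictly inside
the circumcircle of a triangle, and the two angles opposite to an interior edge add up to at most
$\pi$. A triangle is \emph{regular} if its circumradius is less than $1-\kappa$, and \emph{flat}
otherwise.

\begin{lemma}
\label{le:regular}
All sides of regular triangles have length $1+O(\eta)$. The regular triangles cover $T$ up to an
area of $O(\eta)$.
\end{lemma}
\begin{proof}
For a triangle $\Delta$ we denote the side lengths by $1\le\ell_1\le\ell_2\le\ell_3$ and the largest
angle by $\theta$. If $g$ edges lie on the boundary of $H$, then by Euler's formula there are $2k-g-2$
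triangles. Hence
\begin{equation}
\label{eq:euler}
\Phi(H)-k=\sum_{\Delta}\Bigl(\frac{2}{\sqrt3}\area(\Delta)-\frac12\Bigr)
+\frac12\sum_{e\subseteq\partial H}(|e|-1).
\end{equation}

Let $\Delta$ be flat. By Lemma~\ref{le:cover} its circumcenter lies outside $T$, so that
$\theta>\pi/2$. Suppose that its longest side also belongs to a triangle $\Delta'$, with opposite
angle $\theta'$. Then $\theta'\le\pi-\theta<\pi/2$ and hence $\sin\theta'\le\sin\theta$. By the law of
sines, the circumradius of $\Delta'$ is at least that of $\Delta$. So $\Delta'$ is flat and obtuse as
well, and the common side is one of its two shorter sides. We conclude that the longest sides of flat
triangles are pairwise distinct, and that each of them is a boundary edge or a shorter side of a flat
triangle. As all edges have length at least $1$,
\[
\sum_{e\subseteq\partial H}(|e|-1)\ \ge\ \sum_{\Delta\text{ flat}}
\bigl((\ell_3-1)-(\ell_1-1)-(\ell_2-1)\bigr).
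\]
Together with \eqref{eq:euler} and Lemma~\ref{le:cover}, this gives
\begin{equation}
\label{eq:budget}
2\eta\ \ge\ \sum_{\Delta\text{ regular}}\frac12\Bigl(\frac{\ell_1\ell_2\sin\theta}{\sin(\pi/3)}-1\Bigr)
+\sum_{\Delta\text{ flat}}\Bigl(\frac{2}{\sqrt3}\area(\Delta)-\frac{\ell_1+\ell_2-\ell_3}{2}\Bigr).
\end{equation}
A flat triangle with semiperimeter $s\ge3/2$ has area $s(s-\ell_3)\tan(\theta/2)\ge\frac32(s-\ell_3)$.
Its term in \eqref{eq:budget} is therefore at least $(2/\sqrt3-2/3)\area(\Delta)\ge\area(\Delta)/3$.
In a regular triangle every angle has sine greater than $(1+\kappa)/2$, and hence exceeds
$\pi/6+\kappa/2$. Thus $\pi/3\le\theta\le2\pi/3-\kappa$, and its term is non-negative too.

It follows that the flat triangles have total area at most $6\eta$, which together with
Lemma~\ref{le:cover} proves the second claim. It also follows that every regular triangle satisfies
$\ell_1\ell_2\le1+4\eta$ and $\sin\theta\le(1+4\eta)\sin(\pi/3)$. On the interval
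$[\pi/2,2\pi/3-\kappa]$ the sine is at least $\sin(\pi/3)+\kappa/3$, which is too large because
$\eta\le10\eps_0\kappa$. Hence $\theta=\pi/3+O(\eta)$, and the first claim follows.
\end{proof}

Since $\eps_0$ is small, every disk of radius $0.01$ inside $T$ meets a regular triangle.

\begin{lemma}
\label{le:neighbor}
Let $pq$ be a side of a regular triangle $\Delta$, and let its midpoint $z$ be at distance at least
$1/4$ from the boundary of $T$. Then $pq$ is a side of a second regular triangle.
\end{lemma}
\begin{proof}
Take a disk of radius $0.01$ that is disjoint from $\Delta$ and lies within distance $0.03$ of $z$.
It meets a regular triangle $\Delta'\ne\Delta$. As $z$ is not in the interior of $\Delta'$, some side
$p'q'$ of $\Delta'$ passes within distance $0.03$ of $z$. The points $p$ and $q$ have distance at
least $0.5$ from $z$. By the parallelogram law, all other points of $S$ have distance at least
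$\sqrt{1-|p-q|^2/4}>0.8$ from $z$. So $\{p',q'\}\ne\{p,q\}$ would imply
$|p'-q'|\ge0.5+0.8-0.06$, which contradicts Lemma~\ref{le:regular}.
\end{proof}

\begin{theorem}
\label{th:stable}
Let $N\ge2$ and $0\le\eps\le\eps_0/N^3$. Let $S$ be a $1$-dispersed set of $(N+1)(N+2)/2$ points in an
equilateral triangle of side $N+\eps$. Then there is a bijection between $S$ and the grid points under
which corresponding points have distance $O(N^3\eps)$.
\end{theorem}
\begin{proof}
Let $o$ be a corner of $T$, and let $p\in S$ satisfy $|p-o|\le4\eta$. Some regular triangle $\Delta_0$
contains a point within distance $0.03$ of $o$. That point is within distance $0.6$ of a vertex of
$\Delta_0$. This vertex is at distance less than $1$ from $p$, and so it equals $p$. The other two
vertices lie in $T$, have distance $1+O(\eta)$ from $o$, and are seen from $o$ at an angle of
$\pi/3+O(\eta)$. Therefore $\Delta_0$ agrees with the corner cell at $o$ up to an error of $O(\eta)$.

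Every cell can be reached from the corner cell by crossing at most $2N$ sides of cells. We claim that
the cell reached after $t$ crossings has a regular triangle $\Delta_t$ whose side vectors differ from
those of the cell by $O((t+1)\eta)$, and whose vertices differ from those of the cell by
$O((t+1)^2\eta)$. As $N^2\eta\le\eps_0$, these errors are less than $0.1$. The next side to be crossed
has its midpoint at distance at least $\sqrt3/4$ from the boundary of $T$. Hence
Lemma~\ref{le:neighbor} applies to the corresponding side of $\Delta_t$, and gives a regular triangle
$\Delta_{t+1}$ on its other side. Up to $O(\eta)$, the two new side vectors arise from the common side
by rotations through $\pm\pi/3$, exactly as for the cells. Rotations preserve the length of the error
vector. So the error of the sides grows by an additive $O(\eta)$, and the error of the vertices grows by
an additive $O((t+1)\eta)$. This proves the claim.

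Thus every grid point has a point of $S$ within distance $O(N^2\eta)=O(N^3\eps)$, and this distance is
less than $0.1$. Different grid points obtain different points of $S$, and both sets have size $k$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{NEXP-completeness results for simple polygons}
\label{sec:main}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We now translate the nine shift constraints of Lemma~\ref{le:shift} into an instance of {\pdisp} with
$\delta=1$. Hidden constants may depend on $B$, and we assume that $n$ is sufficiently large. Let
\[
M=2L+1,\qquad N=6M,\qquad k=\tfrac12(N+1)(N+2),\qquad
\gamma=N^{-11},\qquad \sigma=\frac{\gamma}{12B},\qquad \tau=\gamma^2.
\]
We will stretch the hexagonal lattice horizontally by about $\gamma$, so that only two of its three
directions remain tight. The lines in these two directions can then slide independently. One unit of a
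variable $x_r$ corresponds to a slide by $\sigma$, and $\tau$ is a much smaller tolerance.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Construction of the polygon}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
We first determine positive rational numbers $c$ and $h$ with
\[
c^2+h^2=1\qquad\text{and}\qquad 1+\gamma\le2c\le1+2\gamma.
\]
For this we put $c=(1-t^2)/(1+t^2)$ and $h=2t/(1+t^2)$. Since $c$ is decreasing in $t\in[0,1]$ with
$|dc/dt|\le2$, binary search finds a suitable multiple $t$ of $\gamma/4$. With the unit vectors
$e=(c,h)$ and $f=(-c,h)$, the \emph{sites} are the $k$ points
\[
p(i,j)=ie+jf=\bigl((i-j)c,\,(i+j)h\bigr)\qquad\text{for integers } i,j\ge-2M\text{ with } i+j\le2M.
\]
We usually refer to a site by its pair $(i,j)$. The convex hull of the sites is a triangle with its
centroid at the origin and a horizontal top side. Let $T^+$ be this triangle, scaled by $1+\gamma$.
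The polygon will result from $T^+$ by removing thirteen \emph{obstacles} and thirteen \emph{channels}.

For $r=1,\ldots,M-1$, the \emph{loop} of the variable $x_r$ is the parallelogram whose top, right,
bottom and left corners are the sites
\[
\mathsf T_r=(M-r,\,r),\qquad \mathsf R_r=(M-r,\,-r),\qquad
\mathsf B_r=(r-M,\,-r),\qquad \mathsf L_r=(r-M,\,r).
\]
These corners lie on the four sides of the rectangle $[-Mc,Mc]\times[-Mh,Mh]$; see
Figure~\ref{fig:loops}. The first four obstacles are \emph{walls} just outside this rectangle.
\begin{itemize}
\item The top wall is $[-(M-\frac54)c,\,(M-\frac54)c]\times[Mh+\tau,\,(M+\frac14)h]$.
\item The right wall is $[Mc+\tau,\,(M+\frac34)c]\times[-(M-\frac74)h,\,(M-\frac74)h]$.
\item The bottom wall and the left wall are their reflections in the origin.
\end{itemize}

\begin{figure}[tb]
\begin{center}
\unitlength=0.95mm
\begin{picture}(100,78)(-50,-39)
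\linethickness{0.9mm}
\put(-15,31.3){\line(1,0){30}}
\put(-15,-31.3){\line(1,0){30}}
\put(19.3,-24){\line(0,1){48}}
\put(-19.3,-24){\line(0,1){48}}
\linethickness{0.4mm}
\polyline(6,30)(18,10)(-6,-30)(-18,-10)(6,30)
\linethickness{0.12mm}
\polyline(-6,30)(18,-10)(6,-30)(-18,10)(-6,30)
\multiput(-9,17.6)(0,1.6){4}{\line(1,0){18}}
\put(-9,17.6){\line(0,1){4.8}}
\put(0,20){\circle*{1.4}}
\put(6,30){\circle*{1.4}}
\put(18,10){\circle*{1.4}}
\put(-6,-30){\circle*{1.4}}
\put(-18,-10){\circle*{1.4}}
\put(-6,30){\circle*{1.4}}
\put(7,35.5){\makebox(0,0){$\mathsf T_r$}}
\put(-7,35.5){\makebox(0,0){$\mathsf T_{r+s}$}}
\put(24,10){\makebox(0,0){$\mathsf R_r$}}
\put(-6,-35.5){\makebox(0,0){$\mathsf B_r$}}
\put(-24,-10){\makebox(0,0){$\mathsf L_r$}}
\put(28,20){\vector(-1,0){18}}
\put(29,20){\makebox(0,0)[l]{\small comb}}
\end{picture}
\end{center}
\caption{The four walls and the loops of $x_r$ and $x_{r+s}$. The loops cross in a test site, where a
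comb restricts the height of the facility. The comb is not drawn to scale, and channels are omitted.}
\label{fig:loops}
\end{figure}

Now consider a shift constraint $(s,I,D)$. For $r\in I$, the loops of $x_r$ and $x_{r+s}$ cross in the
\emph{test site} $(M-r-s,\,r)$. The test sites of the constraint are consecutive sites on the
horizontal line at height $Y=(M-s)h$. Let $X^-$ and $X^+$ be their smallest and largest horizontal
coordinates. We create one more obstacle for the constraint.
\begin{itemize}
\item The \emph{comb} of $(s,I,D)$ is the rectangle
$[X^--\frac34c,\,X^++\frac34c]\times[Y-\frac14h,\,Y+\frac14h]$, from which we delete for every
$d\in D$ the \emph{lane}
\[
\Bigl(X^--\tfrac14c,\ X^++\tfrac34c\Bigr]\times
\Bigl(Y+\frac{\sigma d}{2h}-\tau,\ Y+\frac{\sigma d}{2h}+\tau\Bigr).
\]
\end{itemize}
The lanes have disjoint closures and are open to the right, so every comb is a simple polygon with
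$O(1)$ vertices. The bounding rectangles of the thirteen obstacles are pairwise disjoint. Indeed,
$1\le r<r+s\le M-1$ implies $|X^\pm|\le(M-3)c$ and $0<Y\le(M-1)h$, which separates the combs from the
walls. Combs with different shifts lie at different heights. Combs with the same shift have disjoint
sets of test sites, and the sites on a horizontal line are $2c$ apart. All obstacles lie in the interior
of $T^+$, because they lie in the region $|i|+|j|\le M+1$.

It remains to get rid of the holes. A \emph{strip} is a vertical strip of width $c/4$ centered at a
horizontal coordinate in $(\ZZ+\frac12)c$. Strips have distance at least $\frac38c$ from all sites. The
horizontal range of every obstacle contains at least one strip, and every strip that it does not
contain is disjoint from it. For every obstacle we select a strip in its range. The \emph{channel} of
the obstacle follows this strip from the top side of the obstacle upwards, until it reaches the bottom
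side of another obstacle or the top side of $T^+$. Finally, $P$ is the closure of what remains of $T^+$
after removing all obstacles and channels.

The region $P$ is a simple polygon. To see this, remove the obstacles together with their channels in
order of decreasing top side. In each step we remove a simple polygon that meets the current boundary
exactly in the upper end of its channel, and this leaves a simple polygon. Moreover $P$ has $O(1)$
vertices, all its coordinates have $O(\log m)$ bits, and it can be computed in polynomial time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Correctness of the reduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In both directions of the proof there will be one facility $p(i,j)+u(i,j)$ for every site. We describe
its displacement $u=(u_1,u_2)$ by the inner products $a=\langle u,e\rangle$ and $b=\langle u,f\rangle$,
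which satisfy
\begin{equation}
\label{eq:ab}
a-b=2c\,u_1\qquad\text{and}\qquad a+b=2h\,u_2.
\end{equation}

\begin{lemma}
\label{le:yes}
If $m\in A$, then $P$ contains a $1$-dispersed set of $k$ points, all of which have distance at least
$\tau$ from the boundary of $P$.
\end{lemma}
\begin{proof}
Let $x_1,\ldots,x_{M-1}\in[0,B]$ satisfy the shift constraints. For $r=1,\ldots,M-1$ and all $i,j$ we
put
\[
a(i,r)=-\sigma x_r,\qquad a(i,-r)=\sigma x_r,\qquad
b(M-r,j)=\sigma x_r,\qquad b(r-M,j)=-\sigma x_r.
\]
All other values of $a$ and $b$ are zero. Thus $a$ depends only on $j$, and $b$ depends only on $i$.
Since $|a|,|b|\le\gamma/12$, equation \eqref{eq:ab} gives $|u|\le\gamma/4$.

If two sites differ by $e$, then the difference of their facilities has inner product exactly $1$ with
$e$, and hence length at least $1$. The same holds for $f$. If two sites differ by $e-f$, then their
facilities have distance at least $2c-\gamma/2>1$. All other pairs of sites are more than $3/2$ apart.
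So the facilities are $1$-dispersed.

The triangle $T^+$ contains the disk of radius $\gamma$ around every site, and all facilities are far
from the channels. The only sites at distance less than $c/4$ from an obstacle are the loop corners
along a wall and the test sites of a comb. At $\mathsf T_r$ and $\mathsf B_r$ we have $a+b=0$, and at
$\mathsf R_r$ and $\mathsf L_r$ we have $a-b=0$. By \eqref{eq:ab} these facilities move parallel to
their walls and keep distance $\tau$ from them. At a test site $(M-r-s,\,r)$ we have
$u_2=\sigma(x_{r+s}-x_r)/(2h)$. As $x_{r+s}-x_r\in D$, the facility lies on the center line of a lane.
\end{proof}

\begin{lemma}
\label{le:no}
If $P$ contains a $(1-\tau)$-dispersed set of $k$ points, then $m\in A$.
\end{lemma}
\begin{proof}
Let $S$ be such a set. Replacing $c$ and $h$ by $1/2$ and $\sqrt3/2$ moves every site by $O(N\gamma)$,
and turns the sites into the grid points of an equilateral triangle $T^\circ$ of side $N$ centered at
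the origin. The $1$-dispersed set $S/(1-\tau)$ lies in $(1+O(\gamma))T^\circ$. Hence
Theorem~\ref{th:stable} applies with $\eps=O(N\gamma)$. It shows that $S$ consists of one facility
$p(i,j)+u(i,j)$ for every site, where
\[
|u(i,j)|=O(N^4\gamma)=O(N^{-7}).
\]

Consider two sites $(i,j)$ and $(i+1,j)$, and let $v=u(i+1,j)-u(i,j)$. From
$|e+v|^2\ge(1-\tau)^2\ge1-2\tau$ we obtain
\[
a(i+1,j)-a(i,j)=\langle v,e\rangle\ \ge\ -\tau-\tfrac12|v|^2\ \ge\ -O(N^8\gamma^2).
\]
Let us write $y\lesssim y'$ for $y\le y'+O(N^9\gamma^2)$, and $y\approx y'$ if $y\lesssim y'$ and
$y'\lesssim y$. We will only chain a constant number of these relations. Summing up at most $N$ of the
above inequalities, and arguing in the same way for $f$, we get
\begin{equation}
\label{eq:monotone}
a(i,j)\lesssim a(i',j)\ \text{ for } i\le i',\qquad\qquad b(i,j)\lesssim b(i,j')\ \text{ for } j\le j'.
\end{equation}

The displacements are much smaller than the thickness of the walls. So the facility at a loop corner
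moves by at most $\tau$ towards its wall. By \eqref{eq:ab} this yields
\begin{equation}
\label{eq:walls}
a(\mathsf T_r)\lesssim-b(\mathsf T_r),\qquad a(\mathsf R_r)\lesssim b(\mathsf R_r),\qquad
-a(\mathsf B_r)\lesssim b(\mathsf B_r),\qquad b(\mathsf L_r)\lesssim a(\mathsf L_r).
\end{equation}
We now walk once around the loop, and alternately use \eqref{eq:monotone} and \eqref{eq:walls}:
\[
a(\mathsf L_r)\lesssim a(\mathsf T_r)\lesssim-b(\mathsf T_r)\lesssim-b(\mathsf R_r)\lesssim
-a(\mathsf R_r)\lesssim-a(\mathsf B_r)\lesssim b(\mathsf B_r)\lesssim b(\mathsf L_r)\lesssim
a(\mathsf L_r).
\]
The chain is closed, and so all its relations hold with $\approx$. Define $x_r=b(\mathsf T_r)/\sigma$.
By \eqref{eq:monotone}, the values along a side of the loop are squeezed between the values at its two
ends. For the two upper sides this means
\begin{equation}
\label{eq:sides}
a(i,r)\approx-\sigma x_r\ \text{ for } |i|\le M-r,\qquad\qquad
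b(M-r,j)\approx\sigma x_r\ \text{ for } |j|\le r.
\end{equation}

Finally, take a shift constraint $(s,I,D)$ and some $r\in I$. We apply the first relation in
\eqref{eq:sides} for $r$ and the second one for $r+s$. At the test site $(M-r-s,\,r)$ this gives
$2h\,u_2=a+b\approx\sigma(x_{r+s}-x_r)$. The facility of this site lies in $P$ and in the interior of
the bounding rectangle of the comb, hence in the closure of a lane. So $2h\,u_2\approx\sigma d$ for some
$d\in D$. The sequence $x_1,\ldots,x_{2L}$ therefore satisfies all shift constraints with error
\[
O(N^9\gamma^2/\sigma)=O(N^9\gamma)=O(N^{-2}).
\]
For large $n$ this is less than $1/(10L)$, and Lemma~\ref{le:shift} yields $m\in A$.
\end{proof}

Scaling turns the distance $1$ into any other fixed distance, and for large $n$ we have
$k^{-12}\le\tau$. The reduction increases the input length only by a constant factor, and
$A\notin\mathrm{NTIME}(2^\ell)$. Hence Lemmas~\ref{le:yes} and~\ref{le:no} give our main result.

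\begin{theorem}
\label{th:main}
Fix a rational number $\delta>0$. For simple polygons $P$ with a bounded number of vertices, it is
NEXP-hard to distinguish the case $\disp{\delta}{P}\ge k$ from the case $\disp{\delta'}{P}<k$, where
$\delta'=(1-k^{-12})\delta$. Furthermore, there is a constant $\beta>0$ such that {\pdisp} does not lie
in $\mathrm{NTIME}(2^{\beta\ell})$. In particular, {\pdisp} lies neither in P nor in NP. \qed
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Containment in NEXP}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In the \emph{finite-precision version} of {\pdisp}, the input also contains a rational number $\delta'$
with $0<\delta'<\delta$. We must accept if $\disp{\delta}{P}\ge k$ and reject if $\disp{\delta'}{P}<k$,
and in the remaining cases either answer is allowed.

Suppose that $P$ contains a $\delta$-dispersed set of size $k$. Triangulate $P$, and round the
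barycentric coordinates of every point within its triangle. With polynomially many bits, the points
stay in $P$ and move by at most $(\delta-\delta')/2$. A nondeterministic machine can thus guess $k$
points of polynomial encoding length, and check in exponential time that they form a
$\delta'$-dispersed subset of $P$. The exact question is an existential sentence over the reals of
exponential length, and by Canny \cite{Canny} such sentences can be decided in space polynomial in
their length.

\begin{theorem}
\label{th:complete}
The finite-precision version of {\pdisp} is NEXP-complete as a promise problem. The exact version is
NEXP-hard and lies in EXPSPACE. \qed
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The higher-dimensional cases}
\label{sec:higher}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
In the \emph{ball packing problem} we are given a rational polyhedral container $Q$, a rational radius
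and an integer $k$. The question is whether $Q$ contains $k$ balls of this radius with pairwise
disjoint interiors. Here the entire balls have to lie in $Q$, and not just their centers.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Polyhedra in three dimensions}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
Let $P$, $k$ and $\tau$ be as in Section~\ref{sec:main}, and let $W=[-2N,2N]^2$. We pack balls of
diameter $1$ into
\[
Q=\bigl(W\times[0,\,1-\tau^2]\bigr)\ \cup\ \bigl(P\times[0,1]\bigr).
\]
This is a flat box with a shallow plateau of shape $P$ on top, and so it is homeomorphic to a ball.

Every ball in $Q$ has its center at height $1/2$. Its topmost point has height $1$ and hence lies above
$P$. So a packing of $k$ balls projects onto a $1$-dispersed set of $k$ points in $P$, and
Lemma~\ref{le:no} gives $m\in A$. Conversely, if $m\in A$, we center the balls at height $1/2$ above the
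points of Lemma~\ref{le:yes}. The part of such a ball above height $1-\tau^2$ projects onto a disk of
radius $\sqrt{\tau^2-\tau^4}<\tau$, and this disk lies in $P$. Hence the balls form a packing in $Q$.

\begin{theorem}
\label{th:3d}
Ball packing in $\RR^3$ is NEXP-hard, even if the container is homeomorphic to a ball and has a bounded
number of vertices. \qed
\end{theorem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\subsection{Convex polytopes}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
A convex region cannot have cuts. Instead we store the tiles in additional coordinates, and reduce
directly from Lemma~\ref{le:tiling}. We now put $N=2n$ and $k=(N+1)(N+2)/2$. The triangle
\[
T=\{x\in\RR^3\mid x\ge0,\ x_1+x_2+x_3=N\}
\]
has side $N\sqrt2$, and we denote its grid point $(i,j,N-i-j)$ by $(i,j)$. Two grid points are
\emph{adjacent} if their difference lies in $\Gamma=\{\pm(1,0),\pm(0,1),\pm(1,-1)\}$. Adjacent grid
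points have distance $\sqrt2$, and all other pairs have distance at least $\sqrt6$. The same set
$\Gamma$ defines adjacency in $(\ZZ/4\ZZ)^2$. There, as in $\ZZ^2$, two adjacent elements have exactly
two common neighbors.

We partition the grid points into seven \emph{zones}: the five blocks of the bottom row $j=0$, the left
side $\{i=0,\,j\ge1\}$, and the rest $\{i,j\ge1\}$. The convex hull of a zone is a point, a segment or a
triangle, and it contains no grid point of another zone. A \emph{label} is a triple $(Z,\rho,t)$ of a
zone $Z$, an \emph{address} $\rho\in(\ZZ/4\ZZ)^2$ and a tile $t$, subject to three rules.
\begin{itemize}
\item If $Z$ is a block of the bottom row, then $\rho_2=0$ and $t$ has the bottom color of this block.
\item If $Z$ is the left side, then $\rho_1=0$.
\item If $Z=\{(0,0)\}$ then $\rho=(0,0)$, and if $Z=\{(1,0)\}$ then $\rho=(1,0)$.
\end{itemize}
Two labels are \emph{compatible} if their addresses are adjacent and their tiles fit in the following
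sense. If one address exceeds the other by $(1,0)$, then its tile fits to the right of the other tile.
If it exceeds the other by $(0,1)$, then its tile fits on top of the other tile.

The number $\mu$ of labels and the compatibility relation do not depend on $m$. We choose for every
label $\lambda$ a set $E_\lambda$ of size $\mu^2$: every incompatible pair of distinct labels receives
one common element, and then the sets are filled up with private elements. Let $v_\lambda$ be the
characteristic vector of $E_\lambda$, divided by $\mu$. The $v_\lambda$ are distinct non-negative
rational unit vectors in a space of constant dimension, and two of them are orthogonal if and only if
their labels are compatible. Our polytope is
\[
C=\conv\bigcup_{\lambda=(Z,\rho,t)}\bigl(\conv Z\times\{v_\lambda\}\bigr).
\]
It has at most $3\mu$ vertices, and they can be computed in polynomial time.

\begin{lemma}
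\label{le:labels}
We have $\disp{2}{C}\ge k$ if and only if every grid point can be given a label of its own zone, so
that adjacent grid points have compatible labels.
\end{lemma}
\begin{proof}
Given such labels, take the points $(x,v_\lambda)\in C$, where $x$ is a grid point and $\lambda$ is its
label. Their squared distance is $2+2$ for adjacent grid points, and at least $6$ otherwise.

Conversely, let $S\subset C$ be $2$-dispersed with $|S|=k$. For distinct points $(x,y)$ and $(x',y')$ of
$S$, the vectors $y$ and $y'$ are non-negative and have length at most $1$. Hence
\begin{equation}
\label{eq:diam}
|y-y'|^2=|y|^2+|y'|^2-2\langle y,y'\rangle\le2,
\end{equation}
and so $|x-x'|\ge\sqrt2$. After scaling, Theorem~\ref{th:stable} with $\eps=0$ shows that the
projections $x$ are exactly the grid points of $T$. For adjacent $x$ and $x'$ we must have equality in
\eqref{eq:diam}, which means $|y|=|y'|=1$ and $\langle y,y'\rangle=0$. A convex combination of distinct
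unit vectors has length $1$ only if it is trivial. Therefore $y=v_\lambda$ for a label
$\lambda=(Z,\rho,t)$ with $x\in\conv Z$, and adjacent grid points have compatible labels.
\end{proof}

\begin{lemma}
\label{le:unfold}
A labeling as in Lemma~\ref{le:labels} exists if and only if $m\in A$.
\end{lemma}
\begin{proof}
If $m\in A$, we give the grid point $(i,j)$ its own zone, the address $(i,j)$ modulo $4$, and its tile
in the tiling of the quadrant.

Conversely, consider a labeling with addresses $\rho(i,j)$. We show by induction on $i+j$ that
$\rho(i,j)=(i,j)$ modulo $4$. For $(0,0)$ and $(1,0)$ this is prescribed. Their common neighbors are
$(0,1)$ and $(1,-1)$, and the rule for the left side gives $\rho(0,1)=(0,1)$. Now assume that the claim
holds on the diagonal $i+j=g$, where $1\le g<N$. For $i,j\ge1$ with $i+j=g+1$, the address $\rho(i,j)$
is a common neighbor of $(i-1,j)$ and $(i,j-1)$, and so it is either $(i,j)$ or $(i-1,j-1)$.
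\begin{itemize}
\item If $\rho(g,1)=(g-1,0)$, then $\rho(g+1,0)$ is a common neighbor of $(g,0)$ and $(g-1,0)$. Both
common neighbors violate the rule for the bottom row. Hence $\rho(g,1)=(g,1)$.
\item If $\rho(i+1,j-1)=(i+1,j-1)$, then $\rho(i,j)\ne(i-1,j-1)$, because $(2,0)\notin\Gamma$. So the
claim spreads along the diagonal to all its points with $i,j\ge1$.
\item For the two ends this leaves $\rho(g+1,0)\in\{(g+1,0),(g-1,1)\}$ and
$\rho(0,g+1)\in\{(0,g+1),(1,g-1)\}$. The rules for the bottom row and the left side select the first
option in both cases.
\end{itemize}
As all addresses are correct, compatibility implies that the tiles form a tiling of the grid points.
These include the square $0\le i,j\le n-1$, and Lemma~\ref{le:tiling} gives $m\in A$.
\end{proof}

It remains to turn $C$ into a rational container. As $C$ has a constant number of vertices in constant
dimension, we can compute in polynomial time a description of $C$ by a constant number of rational
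inequalities $\langle\alpha_i,z\rangle\le\beta_i$. With one more coordinate $\zeta$ we define the convex
polytope
\[
Q=\Bigl\{(z,\zeta)\ \Big|\ -1\le\zeta\le1,\quad
\langle\alpha_i,z\rangle+\frac{|\alpha_i|^2-1}{2}\,\zeta\le\beta_i+\frac{|\alpha_i|^2+1}{2}
\ \text{ for all } i\Bigr\}.
\]
The normal vector of the $i$th inequality has length $(|\alpha_i|^2+1)/2$. Hence the ball of radius $1$
around $(z,\zeta)$ lies in $Q$ if and only if $\zeta=0$ and $z\in C$. So $k$ unit balls can be packed
into $Q$ if and only if $\disp{2}{C}\ge k$. Appending zero coordinates to $C$ raises the dimension as
far as desired, and Lemmas~\ref{le:labels} and~\ref{le:unfold} give our last result.

\begin{theorem}
\label{th:convex}
There is a constant $d_0$ such that for every fixed $d\ge d_0$, dispersion and ball packing in $\RR^d$
are NEXP-hard for convex polytopes with a bounded number of facets. \qed
\end{theorem}

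%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
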